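\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\pw}{{\bf pw}}
\newcommand{\td}{{\bf td}}
\newcommand{\ctw}{{\bf ctw}}
\newcommand{\p}{{\bf p}}
\newcommand{\spare}{{\rm spare}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\begin{frontmatter}

\title{Pathwidth and Graph Searching are W[1]-hard\\ when Parameterized by Treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We study the problem of computing how many searchers are needed to clean a graph of small treewidth $w$. Bodlaender and Kloks showed that pathwidth, and hence the node search number, can be computed in polynomial time for every fixed $w$. The degree of their polynomial grows with $w$. We prove that this growth cannot be avoided: computing pathwidth is W[1]-hard when parameterized by treewidth, and it requires time $n^{\Omega(w)}$ under the Exponential Time Hypothesis. The same holds for the node, edge and mixed search numbers, with or without the demands of monotonicity and connectivity, as well as for treedepth and for connected treewidth. Our main tool is a thickened version of the three-branch obstructions for graph searching.
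\end{abstract}

\end{frontmatter}

\section{Introduction}

A {\em search game} is played on a graph that hides a fast and invisible fugitive. An edge where he may be located is {\em contaminated}, and initially all edges are. A move places a searcher on a vertex, removes a searcher, or slides a searcher along an edge. There are two rules for cleaning an edge.
\begin{itemize}
\item[{\bf A}:] Both of its ends carry a searcher.
\item[{\bf B}:] A searcher slides along it.
\end{itemize}
{\em Node searching} uses rule {\bf A} and no sliding, {\em edge searching} uses only rule {\bf B}, and {\em mixed searching} uses both. A clean edge becomes contaminated again whenever an unguarded path joins it to a contaminated edge. The aim is to clean the whole graph with as few searchers as possible.

\paragraph{Search numbers}
A strategy is {\em monotone} if no edge is ever recontaminated, and {\em connected} if the clean edges always form a connected subgraph~\cite{BFFFNST}. In each of the three games we may impose neither, one or both of these demands. We call the twelve resulting parameters the {\em search numbers}. The unrestricted node search number is the pathwidth plus one~\cite{KP85,KP86,Moh}.

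We also consider two related parameters. {\em Treedepth} is the number of searchers needed when only the most recently placed searcher may be removed~\cite{GHT}. {\em Connected treewidth} corresponds to monotone connected node searching against a visible fugitive, or equivalently a lazy one~\cite{APT,FN}.

\paragraph{Obstructions}
The unrestricted search numbers are closed under minors, so the graphs that $k$ searchers can clean have a finite obstruction set. The connected ones are not closed under minors. Best, Gupta, Thilikos and Zoros~\cite{BGTZ} determined the contraction obstructions for connected mixed searching with two searchers. For larger $k$ they built doubly exponentially many obstructions, each consisting of three recursively defined branches. Algorithms for fixed $k$ are known for pathwidth~\cite{Bod,BK} and for connected pathwidth~\cite{DOR,KPT}.

All these results concern a bounded number of searchers. The three-branch recursion, which goes back to Parsons~\cite{Par}, shows that this number is unbounded already on trees.

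\paragraph{Graphs of bounded treewidth}
Many of these parameters can be computed efficiently on trees; see, for instance,~\cite{BFFFNST,EST}. An $n$-vertex graph of treewidth $w$ has pathwidth and treedepth $O(w\log n)$~\cite{BGHK}. Using this bound, Bodlaender and Kloks~\cite{BK} proved in 1996 that pathwidth can be computed in polynomial time for every fixed $w$, with an exponent that depends on $w$. For treedepth, the algorithm of Reidl, Rossmanith, S\'anchez Villaamil and Sikdar~\cite{RRSS} gives time $n^{O(w^2)}$. Mescoff, Paul and Thilikos~\cite{MPT} compute connected treewidth in polynomial time when $w\leq 2$. Groenland, Joret, Nadara and Walczak~\cite{GJNW} obtain a running time whose exponent does not depend on $w$, at the price of approximating pathwidth within a factor $O(w\sqrt{\log w})$.

The natural question is whether an exact algorithm with running time $f(w)\cdot n^{O(1)}$ exists. To our knowledge, this was open for each of the above parameters. NP-hardness is known for weighted trees~\cite{Der,DN,MT,MS}. However, the weights in those proofs grow with the input, and so does the treewidth of the corresponding unweighted graphs.

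\paragraph{Our results}
We answer the question in the negative for all these parameters.

\begin{theorem}\label{main}
Let $\p$ be pathwidth, any of the twelve search numbers, treedepth, or connected treewidth. Consider the problem of deciding whether $\p(G)\leq k$, given $k$, a connected $n$-vertex graph $G$, and a tree decomposition of $G$ of width at most $w$.
\begin{itemize}
\item[1.] The problem is {\rm W[1]}-hard when parameterized by $w$.
\item[2.] If the Exponential Time Hypothesis holds, then there is a $\delta>0$ such that, for every sufficiently large fixed $w$, the problem cannot be solved in time $O(n^{\delta w})$.
\end{itemize}
\end{theorem}

In particular, the theorem applies to the connected and the connected monotone mixed search numbers of~\cite{BGTZ}. For pathwidth, hardness persists when an additive error of $w^{1-\varepsilon}$ is allowed (Corollary~\ref{approx}). We prove lower bounds only, and we do not determine the optimal exponent. For treedepth, for example, it lies between $\Omega(w)$ and $O(w^2)$.

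Our starting point is that the three-branch trees, thickened by a factor $t$, have treewidth $O(t)$ and need $m$ searchers while having only about $t\cdot 3^{m/t}$ vertices. Attaching such a graph to a vertex forces the search to visit that vertex at a moment when few searchers are busy elsewhere. Heavy branches are used in a similar way in the proofs for weighted trees cited above. With thickened branches, a graph of polynomial size can force $\Theta(t\log n)$ successive decisions, which is enough to encode a clique.

The difficulty is that a graph of small treewidth has small separators. By guarding one of them, the searchers could handle the remaining pieces one at a time. The main part of the proof (Section~\ref{sec:pw}) rules this out. It produces a growing family of paths that must all be guarded simultaneously, so that there is never room to guard such a separator. Sections~\ref{sec:td} and~\ref{sec:ctw} treat treedepth and connected treewidth.

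\section{Preliminary Definitions and Results}

Graphs are finite and simple. For a vertex set $C$, we write $N(C)$ for the set of vertices outside $C$ that have a neighbour in $C$.

\subsection{Decompositions.}

A {\em path decomposition} of $G$ is a sequence $X_1,\ldots,X_s$ of vertex sets, called {\em bags}, such that every edge lies in a bag and every vertex lies in a non-empty interval of bags. We call the indices {\em times}. A subgraph is {\em alive} at time $\tau$ if it meets $X_\tau$. We use two standard facts: a connected subgraph is alive during an interval of times, and vertices that pairwise share a bag all lie in a common bag. We write $\theta(G)=\pw(G)+1$ for the least possible size of a largest bag. The empty graph has $\theta=0$.

An {\em elimination forest} of $G$ is a rooted forest on $V(G)$ in which the ends of every edge of $G$ are comparable in the ancestor order. Its {\em height} is the largest number of vertices on a root-to-leaf path. The treedepth $\td(G)$ is the least height of an elimination forest.

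An ordering of $V(G)$ is {\em connected} if each of its non-empty prefixes induces a connected subgraph. Its {\em cost} is the maximum of $|N(C)|$ over all prefixes $S$ and all components $C$ of $G-S$. The connected treewidth $\ctw(G)$ is the least cost of a connected ordering~\cite{APT}.

\subsection{Blow-ups.}

Let $B$ be a graph with positive integer vertex weights $\omega$. Its {\em blow-up} is obtained by replacing each vertex $v$ by a clique $Q_v$ of size $\omega(v)$, and making $Q_u$ complete to $Q_v$ for every edge $uv$. We write $B[t]$ for the blow-up in which all weights equal $t$. In an elimination forest of $B$, the {\em weighted depth} of $v$ is the total weight of $v$ and its ancestors.

\begin{lemma}\label{blow}
Let $G$ contain the blow-up of $B$. For some vertices $u$ of $B$, let $H_u$ be a subgraph of $G$ that is disjoint from this blow-up and complete to $Q_u$.
\begin{itemize}
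\item[a)] If $\theta(G)\leq K$, then $B$ has a path decomposition in which all bags have weight at most $K$ and each such $u$ lies in a bag of weight at most $K-\theta(H_u)$.
\item[b)] If $\td(G)\leq K$, then $B$ has an elimination forest in which all weighted depths are at most $K$ and each such $u$ has weighted depth at most $K-\td(H_u)$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Let $(Y_\tau)$ be a path decomposition of $G$ with bags of size at most $K$, and put $X_\tau=\{v\mid Q_v\subseteq Y_\tau\}$. Every clique of $G$ lies in a bag, so $(X_\tau)$ is a path decomposition of $B$. Some bag contains $\theta(H_u)$ vertices of $H_u$. These vertices and those of $Q_u$ pairwise share bags, so they all lie in some $Y_\tau$. Then $u\in X_\tau$ and $\omega(X_\tau)+\theta(H_u)\leq K$.

b) Take an elimination forest of $G$ of height at most $K$, and represent each $v$ by the deepest vertex $\hat v$ of $Q_v$. The ancestor order on the representatives defines an elimination forest of $B$. The weighted depth of $v$ is at most the number of vertices of the blow-up on the path from the root to $\hat v$. Moreover, $H_u$ has $\td(H_u)$ pairwise comparable vertices, and each of them is comparable with $\hat u$. Hence one root-to-leaf path contains them together with $\hat u$.
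\end{proof}

It follows that $\theta(B[t])=t\,\theta(B)$ and $\td(B[t])=t\,\td(B)$, the upper bounds being obvious. It also follows that adding a universal vertex raises both $\theta$ and $\td$ by one.

\begin{lemma}\label{heavy}
For all $m\geq 0$ and $t\geq 1$ there are graphs $H(m,t)$ and $H'(m,t)$ with $\theta(H(m,t))=m$ and $\td(H'(m,t))=m$. Each has at most $t(3^{m/t}+1)$ vertices and can be constructed, with a tree decomposition of width at most $3t$, in time polynomial in this bound.
\end{lemma}

\begin{proof}
Let $R_0$ be empty and let $R_1$ be a single vertex. For $q\geq 1$, obtain $R_{q+1}$ from three copies of $R_q$ by adding a vertex with one neighbour in each copy. We recall why $\theta(R_q)=q$. For the upper bound, put the new vertex in all bags. For the lower bound, choose for each copy a bag containing $q$ of its vertices. The middle one of these three bags also meets the connected subgraph formed by the new vertex and the other two copies.

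Write $m=qt+r$ with $0\leq r<t$, and let $H(m,t)$ be $R_q[t]$ with $r$ universal vertices added. Define $H'(m,t)$ in the same way from the path on $2^q-1$ vertices, which has treedepth $q$. The bounds on size and width are immediate.
\end{proof}

\subsection{Graphs with a universal vertex.}

\begin{lemma}\label{universal}
If $G$ has at least two vertices and has a universal vertex, then each search number of $G$ lies between $\theta(G)-1$ and $\theta(G)+1$.
\end{lemma}

\begin{proof}
The node search number equals $\theta(G)$, and the edge and mixed search numbers are at least $\theta(G)-1$~\cite{BS,KP85,KP86,Moh}. Further demands on the strategy can only increase these numbers.

For the upper bound, keep a searcher on the universal vertex $u$ and follow an optimal path decomposition of $G-u$. Each vertex $v$ carries a searcher from its first bag to its last. When $v$ is occupied, clean $uv$ and then the edges from $v$ to the other occupied vertices. In edge searching this takes one additional searcher. The strategy is monotone and connected.
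\end{proof}

\subsection{Grouped formulas.}

All our reductions start from the same problem. A {\em grouped formula} $\Phi$ has $M$ {\em clauses}, each with three {\em positions}. The $3M$ positions are partitioned into $N\geq 3$ non-empty {\em groups}. Each group comes with a list of $2^h$ {\em options}, where $h\geq 1$ and repetitions are allowed. An option assigns a truth value to each position of its group. A {\em solution} chooses one option for each group so that every clause has a true position. We set $\mu=Nh+M$.

A {\em compact reduction} for a parameter $\p$ is an algorithm that takes $\Phi$ and an integer $t\geq 1$, and runs in time
$$\big(2^{h+\mu/t}\,\mu\, t\big)^{O(1)}.$$
It outputs a connected graph $G$, a tree decomposition of $G$ of width $O(t)$, and an integer $k$, such that $\Phi$ has a solution if and only if $\p(G)\leq k$. The hidden constants are absolute.

\begin{lemma}\label{compact}
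If $\p$ has a compact reduction, then Theorem~\ref{main} holds for $\p$.
\end{lemma}

\begin{proof}
1. We reduce from {\sc Clique}, which is W[1]-hard~\cite{DF}. Suppose that we seek a clique of size $\kappa\geq 3$ in a graph with $\nu$ vertices and at least one edge. Label the vertices by strings of $b=\lceil\log_2\nu\rceil$ bits.

Create a group for each pair $i<j$ in $\{1,\ldots,\kappa\}$. Its options are the ordered pairs $(u,v)$ of adjacent vertices, repeated so that there are $2^{2b}$ of them. Such an option assigns $u$ to $i$ and $v$ to $j$. For each $i$, list the $\kappa-1$ groups that involve $i$. For any two consecutive groups of this list and each of the $b$ bits, let $x$ and $x'$ denote this bit of the vertices that the two groups assign to $i$. Add the clauses $(x\vee\neg x'\vee\neg x')$ and $(\neg x\vee x'\vee x')$. Each literal is a position of the group that determines its value.

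The solutions correspond to the cliques of size $\kappa$. We have $h=2b$ and $\mu=O(\kappa^2 b)$. With $t=\kappa^2$, the compact reduction runs in polynomial time and produces width $O(\kappa^2)$.

2. By the Exponential Time Hypothesis and the sparsification lemma~\cite{IPZ}, there is an $\varepsilon>0$ such that {\sc 3-Sat} with $M$ clauses cannot be solved in time $O(2^{\varepsilon M})$. We may assume that there are at least three variables and that each clause has exactly three literals. Such a formula is a grouped formula with one group per variable, $h=1$ and $\mu\leq 4M$.

Hence there is a constant $c$ such that, for fixed $t$, the reduction produces width at most $ct$ in time $2^{cM/t}M^{O(1)}$. Given $w\geq c$, put $t=\lfloor w/c\rfloor$, so that $w\leq 2ct$. An $O(n^{\delta w})$ algorithm for width $w$ would solve {\sc 3-Sat} in time $2^{(2c^2\delta+c/t)M}M^{O(1)}$. This is impossible if $\delta=\varepsilon/(4c^2)$ and $w$ is large.
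\end{proof}

\subsection{Selection trees.}

The {\em selection tree} $T$ of $\Phi$ consists of $N$ complete binary trees of depth $h$, one for each group, that share their root $z$. We call its vertices {\em nodes}. The leaves of the $g$-th binary tree are identified with the options of the $g$-th group.

A {\em fork} $(a,a_0,a_1)$ is a node $a$ together with its two children in one of these binary trees. If the fork lies in the $g$-th tree and its children have depth $d$, then its {\em level} is $(d-1)N+g$. We assign the same level to the two children. Levels range from $1$ to $Nh$. A node that is $\Delta$ steps below a node of level $\lambda$ has level $\lambda+N\Delta$.

A choice of options determines a root-to-leaf path in each binary tree, and therefore one {\em active} fork at each level. The child of an active fork that lies on the path is {\em kept}, and the other child is {\em dropped}.

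\section{Hardness of Pathwidth and the Search Numbers}\label{sec:pw}

\subsection{The construction}

We extend the selection tree $T$ to a weighted graph $B$. All nodes have weight $32$. The new vertices are called {\em tips}, and each tip $u$ has a {\em capacity} $c(u)$ in addition to its weight.

\begin{description}
\item[Bundles.] For each fork $(a,a_0,a_1)$, say of level $\lambda$, and each $i\in\{1,\ldots,16\}$, add five tips of capacity $48(\lambda-1)+3i$. Two have weight $1$ and are adjacent to $a_0$. Two have weight $1$ and are adjacent to $a_1$. The fifth has weight $2$ and is adjacent to $a$, $a_0$ and $a_1$. These tips form the $i$-th {\em bundle} of the fork.
\item[Wires.] For each leaf $a$ and each position of its group, say the $s$-th position of clause $j$, add two adjacent tips of weight $2^{s-1}$, both adjacent to $a$. Their capacity is $48Nh+7j$ if the option $a$ makes this position true, and $48Nh+7j-1$ otherwise. These two tips form a {\em wire}.
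\end{description}

Put $L=48Nh+7M$ and $K=3L+32$.\subsection{Proof strategy}

A {\em schedule} is a path decomposition of $B$ in which every bag has weight at most $K$ and every tip $u$ lies in some bag of weight at most $c(u)$. We prove the following two statements.

\begin{lemma}\label{forward}
If $\Phi$ has a solution, then there is a schedule.
\end{lemma}

\begin{lemma}\label{backward}
If there is a schedule, then $\Phi$ has a solution.
\end{lemma}

We then use the graphs of Lemma~\ref{heavy} to enforce the capacities.

\subsection{From a solution to a schedule}

\begin{proof}[Proof of Lemma~\ref{forward}]
Fix a solution. We first describe how to handle everything below a dropped child. Suppose that the current bag contains a node $a\neq z$. To {\em visit} $a$ we do the following, creating a new bag after each addition or removal of a vertex.
\begin{itemize}
\item If $a$ is a leaf, treat its wires one at a time: add the first tip, add the second, remove the first, and remove the second.
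\item Otherwise, add the two children of $a$. Add and immediately remove each tip in the bundles of their fork. Then visit both children, and remove them.
\end{itemize}
A visit ends with the bag it started from. It covers all edges incident with the proper descendants of $a$ and with the tips it adds.

Suppose that $a$ has level $\lambda$ and that the starting bag has weight $48\lambda$. A tip in a bundle of level $\lambda+N\Delta$, where $\Delta\geq1$, appears in a bag of weight at most $48\lambda+64\Delta+2$. As $N\geq 3$, its capacity is at least
$$48(\lambda+N\Delta-1)+3\ \geq\ 48\lambda+96\Delta+3.$$
A tip of a wire at a leaf of level $\lambda+N\Delta$, where $\Delta\geq 0$, appears in a bag of weight at most $48\lambda+64\Delta+4\leq 48Nh+4$. So the visit respects all these capacities, and its bags have weight at most $48Nh+8$.

We now build two sequences of bags, called {\em left} and {\em right}, each starting from the empty bag. For $\lambda=1,\ldots,Nh$, consider the active fork of level $\lambda$ and treat its bundles in order. On the left, add the two unit tips at the dropped child and one unit tip at the kept child. On the right, add the other two tips of the bundle. After the $i$-th bundle both current bags have weight $48(\lambda-1)+3i$, so the capacities are respected. After the last bundle, add the dropped child on the left and remove its $32$ unit tips. The left bag again has weight $48\lambda$. Visit the dropped child on the left.

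Next, for $j=1,\ldots,M$, take the three wires of clause $j$ at the chosen leaves, in an order that ends with a true position. For each of them, add one tip on the left and the other on the right. The bags have weight at most $48Nh+7j-1$ until the last wire is added, and then they have weight $48Nh+7j$. Again the capacities are respected.

The schedule consists of the left sequence, one central bag, and the right sequence in reverse order. The central bag contains the last bags of both sequences, the root $z$, and all kept children. It covers all the remaining edges, and its weight is $2L+32(Nh+1)\leq K$. Every other bag has weight at most $L+32$, and every vertex lies in a non-empty interval of bags.
\end{proof}

\subsection{Lanes and frames}

Fix a schedule $(X_\tau)$ whose first and last bags are empty. For each tip $u$, fix a time $\tau(u)$ such that $u\in X_{\tau(u)}$ and $\omega(X_{\tau(u)})\leq c(u)$.

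Consider a list of $\Lambda$ paths of $B$, called {\em lanes}. The {\em spare weight} $\spare(v)$ of a vertex is $\omega(v)$ minus the number of lanes that contain $v$. The spare weight of a set is the sum over its elements. A {\em frame} consists of such a list, two times $\alpha<\beta$, and a connected set $Z$ of nodes containing $z$, called the {\em core}, such that the following hold.
\begin{itemize}
\item[(F1)] Every vertex has non-negative spare weight, and every vertex of $Z$ has spare weight at least $8$.
\item[(F2)] Every lane is alive at all times in $[\alpha,\beta]$.
\item[(F3)] The bags $X_\alpha$ and $X_\beta$ have weight at most $\Lambda$.
\item[(F4)] The root $z$ is alive only at times strictly between $\alpha$ and $\beta$.
\end{itemize}
By (F2), every frame satisfies
\begin{equation}\label{load}
\omega(X_\tau)\ \geq\ \Lambda+\spare(X_\tau)\qquad\mbox{for }\alpha\leq\tau\leq\beta .
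\end{equation}

The next lemma shows that a light set of tips with tight capacities must be split evenly between the two sides of the core.

\begin{lemma}\label{split}
Consider a frame, an integer $D\in\{1,\ldots,7\}$, and a set $U$ of tips of total weight $2D$, each of capacity at most $\Lambda+D$. Suppose that each $u\in U$ has a path $P_u$ from $u$ to a neighbour of $Z$, such that
$$\sum_{u\in U:\ v\in P_u}\omega(u)\ \leq\ \spare(v)\qquad\mbox{for every vertex }v.$$
Then some tip of $U$ has capacity exactly $\Lambda+D$. Moreover, $U$ has a partition into sets $U_1$ and $U_2$, each of weight $D$, with the following property. If we add $D$ lanes, each joining a tip of $U_1$ to a tip of $U_2$, and {\rm (F1)} still holds, then the $\Lambda+D$ lanes belong to a frame with core $Z$.
\end{lemma}

\begin{proof}
By (F3) and~\eqref{load}, no vertex of positive spare weight is alive at time $\alpha$ or $\beta$. The core and the paths $P_u$ together induce a connected subgraph that contains $z$, and all its vertices have positive spare weight. By (F4), this subgraph is alive only strictly between $\alpha$ and $\beta$.

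Let $J$ be the interval during which $Z$ is alive. By (F1) and~\eqref{load}, the bags at times in $J$ have weight at least $\Lambda+8$. Hence $\tau(u)\notin J$ for all $u\in U$. Let $U_1$ consist of the tips for which $\tau(u)$ precedes $J$, and let $U_2=U\setminus U_1$.

Suppose that $U_1\neq\emptyset$, and choose $u'\in U_1$ with $\alpha'=\tau(u')$ as large as possible. For each $u\in U_1$, the path $P_u$ is alive at time $\tau(u)\leq\alpha'$. It is also alive at some time in $J$, because it ends at a neighbour of $Z$. So it is alive at time $\alpha'$. The hypothesis on the paths gives $\spare(X_{\alpha'})\geq\omega(U_1)$, and therefore
\begin{equation}\label{tight}
\Lambda+\omega(U_1)\ \leq\ \omega(X_{\alpha'})\ \leq\ c(u')\ \leq\ \Lambda+D .
\end{equation}
Thus $\omega(U_1)\leq D$ in every case, and by symmetry $\omega(U_2)\leq D$. Since the total weight is $2D$, both sets have weight exactly $D$, and equality holds throughout~\eqref{tight}. In particular $c(u')=\Lambda+D$.

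Let $\beta'$ be the least time $\tau(u)$ with $u\in U_2$. The bags at times $\alpha'$ and $\beta'$ have weight $\Lambda+D$, and $J$ lies strictly between these times. The old lanes are alive throughout $[\alpha',\beta']\subseteq[\alpha,\beta]$, and so is every path from $U_1$ to $U_2$. Hence (F2)--(F4) hold for $\alpha'$ and $\beta'$.
\end{proof}

\subsection{From a schedule to a solution}

\begin{proof}[Proof of Lemma~\ref{backward}]
We choose the kept children level by level. After level $\lambda$ we will have a frame with $48\lambda$ lanes, whose core consists of $z$ and the children kept so far. Its lanes will use only children and bundle tips of the active forks of levels at most $\lambda$. For $\lambda=0$, take no lanes, the core $\{z\}$, and the first and last times of the schedule.

Let $\lambda\geq1$. The earlier choices determine the active fork $(a,a_0,a_1)$ of level $\lambda$, and $a$ belongs to the core. No lane contains $a_0$, $a_1$ or a tip in the bundles of this fork. We treat these bundles in order. Each will contribute three lanes, of which at most two pass through either child.

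When we reach the $i$-th bundle, there are $\Lambda=48(\lambda-1)+3(i-1)$ lanes, and each child has spare weight at least $32-2(i-1)\geq 2$. We apply Lemma~\ref{split} to the bundle with $D=3$. For a unit tip $u$, the path $P_u$ consists of $u$ and the child adjacent to it. For the tip $e$ of weight $2$, the path $P_e$ consists of $e$ alone.

One part of the resulting partition consists of $e$ and a single unit tip $u$. The other part consists of the remaining three unit tips. Let $a_s$ be the child adjacent to $u$. We add the following lanes:
\begin{itemize}
\item the path from $u$ through $a_s$ to the other unit tip of the bundle at $a_s$;
\item the two paths from $e$ through $a_{1-s}$ to the two unit tips of the bundle at $a_{1-s}$.
\end{itemize}
These lanes join the two parts, avoid the core, and leave all spare weights non-negative. So we obtain a new frame.

After the sixteen bundles we have added $48$ lanes, each containing exactly one of $a_0$ and $a_1$. One of the two children therefore lies on at most $24$ lanes and has spare weight at least $8$. We keep this child and add it to the core. This completes level $\lambda$.

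After level $Nh$, the core contains one leaf of each binary tree. We claim that these options form a solution. We treat the clauses $j=1,\ldots,M$ in order, starting each with a frame that has $\Lambda=48Nh+7(j-1)$ lanes.

Let $U$ consist of the six tips of the three wires of clause $j$ at the chosen leaves. They are adjacent to the core and lie on no lane. So Lemma~\ref{split} applies, with $D=7$ and one-vertex paths $P_u$. Some tip of $U$ has capacity $48Nh+7j$, which means that clause $j$ has a true position.

The weights in $U$ are $1,1,2,2,4,4$, and the only way to form $7$ from them is $1+2+4$. Hence each wire has one tip in each part of the partition. We add the edge of each wire as a lane, taking it $1$, $2$ or $4$ times according to the weight of its tips. This gives the frame needed for the next clause.
\end{proof}

\subsection{Putting things together}

\begin{lemma}\label{pwred}
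Pathwidth and each of the twelve search numbers have compact reductions.
\end{lemma}

\begin{proof}
Take the blow-up of $B$. For each tip $u$, add a copy $H_u$ of $H(K-c(u),t)$ and make it complete to $Q_u$. Call the resulting graph $G$.

If $\theta(G)\leq K$, then Lemma~\ref{blow}.a gives a schedule. Conversely, take a schedule and replace each $v$ by $Q_v$ in its bags. For each tip $u$, insert next to the bag of time $\tau(u)$ an optimal path decomposition of $H_u$, with the bag of time $\tau(u)$ added to each of its bags. This shows that $\theta(G)\leq K$. By Lemmata~\ref{forward} and~\ref{backward}, $\Phi$ has a solution if and only if $\theta(G)\leq K$.

The graph $B$ has $O(2^h\mu)$ vertices, and $K=O(\mu)$. So $G$ can be built in the required time. Also, $B$ has a tree decomposition of width $3$. Its bags are the sets $\{a,a_0,a_1,u\}$ for the bundle tips $u$ of each fork, and the triangles formed by a wire and its leaf. We blow up these bags and attach the tree decompositions of the graphs $H_u$, with $Q_u$ added to their bags. As all weights are at most $32$, the width is $O(t)$.

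Finally, let $G^+$ be $G[3]$ with a universal vertex added. It has a tree decomposition of width $O(t)$, and $\theta(G^+)=3\theta(G)+1$. Let $\p$ be pathwidth or a search number. By Lemma~\ref{universal},
$$3\theta(G)\ \leq\ \p(G^+)\ \leq\ 3\theta(G)+2 .$$
Hence $\p(G^+)\leq 3K+2$ if and only if $\Phi$ has a solution.
\end{proof}

\begin{corollary}\label{approx}
Let $0<\varepsilon<1$. Unless ${\rm FPT}={\rm W[1]}$, no algorithm with running time $f(w)\cdot n^{O(1)}$, for a computable $f$, approximates the pathwidth of graphs of treewidth at most $w$ within an additive error of $w^{1-\varepsilon}$.
\end{corollary}

\begin{proof}
Take the graph $G$ of Lemma~\ref{pwred} for an instance of {\sc Clique}, and let $w_0=O(\kappa^2)$ bound the size of the bags of its tree decomposition. The graph $G[b]$ has treewidth less than $w=bw_0$. The value $\theta(G[b])$ is at most $bK$ for a positive instance, and at least $bK+b$ for a negative one. Choose $b$, depending only on $w_0$ and $\varepsilon$, so that $2w^{1-\varepsilon}<b$.
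\end{proof}

\section{Hardness of Treedepth}\label{sec:td}

For treedepth, capacities become deadlines. A {\em run} on a connected weighted graph deletes some vertex $v$, which takes $\omega(v)$ units of time, and then continues in all remaining components in parallel. A vertex {\em finishes} when its deletion is complete.

A run defines an elimination forest whose weighted depths are the finishing times. Conversely, in an elimination forest every connected subgraph has a vertex that is an ancestor of all its other vertices. Always deleting this vertex gives a run in which no finishing time exceeds the corresponding weighted depth.

We build a weighted graph $B'$ from the selection tree. Give all nodes weight $3$, and join the two children of every fork by an edge. Each node has {\em deadline} $K'=10Nh+3M+3$. Then add the following pendant vertices.
\begin{itemize}
\item For each node $a\neq z$, say of level $\lambda$, add a neighbour $f_a$ of weight $4$ and deadline $7\lambda$.
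\item For each leaf $a$ of $T$ and each position of its group, say in clause $j$, add a neighbour of weight $1$. Its deadline is $7Nh+3j$ if the option $a$ makes the position true, and $7Nh+3j-1$ otherwise.
\end{itemize}

\begin{lemma}\label{run}
$\Phi$ has a solution if and only if $B'$ has a run that meets all deadlines.
\end{lemma}

\begin{proof}
We call the component that contains $z$ the {\em main} component.

Given a solution, proceed as follows in the main component. At each level, delete the dropped child and then $f_a$, where $a$ is the kept child. Next, for each clause, delete its three unit vertices at the chosen leaves, ending with a true position. Finally, delete $z$ and the $Nh$ kept children. All these vertices meet their deadlines.

A dropped child of level $\lambda$ finishes at time $7\lambda-4$. Its deletion separates from the main component its pendant vertices and everything below it. There we delete the two children of each fork, from top to bottom, and delete each pendant vertex as soon as it is isolated. Consider a node $\Delta\geq0$ steps below the dropped child. This node and its pendant vertices finish by time $7\lambda+6\Delta\leq 7(\lambda+N\Delta)\leq 7Nh$, which meets their deadlines.\medskip

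Conversely, consider a run that meets all deadlines. We claim that, between times $s=7(\lambda-1)$ and $s+7$, it deletes from the main component one child of the active fork of level $\lambda$, and then the pendant vertex of weight $4$ at the other child. We keep this other child.

Suppose that the claim holds for the earlier levels, and let $(a,a_0,a_1)$ be the active fork. At time $s$ the path $f_{a_0}a_0a_1f_{a_1}$ lies in the main component, and both its ends have deadline $s+7$. If the first of its vertices to be deleted were an end, the other end would finish no earlier than $s+8$. So the first is a child $a_i$, and it must finish by time $s+3$. Hence $a_i$ is the very next vertex deleted from the main component. Then $f_{a_{1-i}}$ is still in the main component and must be deleted immediately. This proves the claim.

Thus, at time $7Nh$, the main component contains one leaf of each binary tree, together with its unit vertices. Suppose that, by time $s=7Nh+3(j-1)$, the only further deletions from it were those of the unit vertices of the first $j-1$ clauses. The three unit vertices of clause $j$ have deadlines at most $s+3$. While one of them remains, no vertex of weight at least $3$ can be deleted from the main component. Deleting a unit vertex disconnects nothing. So the three vertices finish at times $s+1$, $s+2$ and $s+3$, and the last one belongs to a true position. By induction on $j$, the chosen options form a solution.
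\end{proof}

\begin{lemma}\label{tdred}
Treedepth has a compact reduction.
\end{lemma}

\begin{proof}
Take the blow-up of $B'$. For each pendant vertex $u$, with deadline $d(u)$, add a copy $H_u$ of $H'(K'-d(u),t)$ and make it complete to $Q_u$. Call the resulting graph $G$.

If $\td(G)\leq K'$, then Lemma~\ref{blow}.b yields a run that meets all deadlines. Conversely, take the elimination forest of such a run, replace each $v$ by a path on $Q_v$, and hang an optimal elimination forest of each $H_u$ below $Q_u$. The height is at most $K'$. By Lemma~\ref{run}, $\Phi$ has a solution if and only if $\td(G)\leq K'$.

The graph $B'$ has $O(2^h\mu)$ vertices, treewidth $2$ and weights at most $4$, and $K'=O(\mu)$. The bounds on time and width follow as in Lemma~\ref{pwred}.
\end{proof}

\section{Hardness of Connected Treewidth}\label{sec:ctw}

Without connectivity, searching for a visible fugitive amounts to computing treewidth, which takes time $f(w)\cdot n$~\cite{Bod}. The hardness in this section is therefore due to connectivity alone. That connectivity can make this game arbitrarily more expensive was shown in~\cite{APT,FN}. We use this phenomenon in the form of a gadget that cannot be crossed in one direction.

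\subsection{Doors}

Put $k=N+6M+2t+4$ and $q=\lfloor k/t\rfloor+1$. Let $R$ be the complete binary tree of depth $q$, with each edge replaced by a path of $t$ edges. We call the cliques $Q_v$ of $R[t]$ {\em layers}.

A {\em door} from a vertex $a$, its {\em tail}, to a vertex $b$, its {\em head}, is a new copy of $R[t]$. Its root layer is complete to $a$, its leaf layers are complete to $b$, and it has no other neighbours.

\begin{lemma}\label{door}
In a connected ordering of cost at most $k$ that starts outside a door, the head precedes all vertices of the leaf layers of this door.
\end{lemma}

\begin{proof}
Suppose not, and let $S$ be the shortest prefix that meets a leaf layer. The head $b$ is not in $S$. Let $C$ be its component after the deletion of $S$. As $S$ is connected, it meets every layer on some root-to-leaf path $P$ of $R$.

For each of the $q$ vertices $v$ of $P$ that have two children, define a path $P_v$ in $R$. It starts at a leaf below the child of $v$ that is not on $P$, ascends to $v$, and then descends $t-1$ edges along $P$. These $q$ paths are disjoint. The first layer of each avoids $S$, and its last $t$ layers meet $S$.

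If some layer of $P_v$ is contained in $S$, consider the first such layer. The preceding layers all meet $C$, so its $t$ vertices belong to $N(C)$. Otherwise every layer of $P_v$ meets $C$, and each of the last $t$ layers contains a vertex of $N(C)$. In total $|N(C)|\geq qt>k$, a contradiction.
\end{proof}

On the other hand, once the tail and the head have both been taken, the door can be ordered layer by layer from its root. Every component that arises inside the door then has at most $2t+2\leq k$ neighbours.

\subsection{The construction}

Put $k_0=N+1+3M$. An {\em item} is a pair formed by an option and a position of its group. If the position lies in clause $j$, then the {\em rank} $\rho(\iota)$ of the item $\iota$ is $3j$ when the option makes the position true, and $3j-1$ otherwise.

The graph $G_0$ has {\em junctions} $u_0,\ldots,u_N$, a vertex $y$, and a vertex $y_\iota$ for each item $\iota$. A {\em gate of size $\ell$} to a vertex $b$ is a path from $u_N$ to $b$ with $\ell$ new inner vertices, each of which is the tail of a door to $b$. We add the following.
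\begin{itemize}
\item For each option of the $g$-th group, add a path from $u_{g-1}$ to $u_g$, called a {\em route}. It has two consecutive inner vertices for each item $\iota$ of this option, and each of the two is the tail of a door to $y_\iota$.
\item Add a door to $y$ from each junction and from each $y_\iota$.
\item Add a gate of size $k-k_0-\rho(\iota)$ to each $y_\iota$, and a gate of size $k-k_0$ to $y$.
\end{itemize}
All gate sizes are positive, and different doors have different tails.

\begin{lemma}\label{rooted}
$\Phi$ has a solution if and only if $G_0$ has a connected ordering of cost at most $k$ that starts at $u_0$.
\end{lemma}

\begin{proof}
A choice of options determines $3M$ {\em chosen} items. Given a prefix $S$, we call a chosen item $\iota$ {\em open} if $y_\iota\notin S$.\medskip

Given a solution, first take the chosen routes from $u_0$ to $u_N$. Then, for $j=M,\ldots,1$, treat the three chosen items of clause $j$, starting with one of rank $3j$. To treat $\iota$, take the path of its gate, ending at $y_\iota$. After all chosen items, take the path of the gate to $y$.

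Until $y$ is taken, each remaining component either contains $y$ or is a door whose tail and head have been taken. The neighbours of the component of $y$ are the taken tails whose heads have not been taken. Along the routes there are at most $N+1+6M\leq k$ of them. Afterwards their number is $k_0$, plus the number of open items, plus the number of inner vertices taken on the current gate. While $\iota$ is treated, at most $\rho(\iota)$ items are open. On the gate to $y$, none is open. So the number never exceeds $k$.

Once $y$ is taken, each unchosen route, with the vertices, gates and doors of its items, forms a component with at most four neighbours. Take the route; this costs at most $4+6M\leq k$. Each of its items then yields a component with four neighbours. Take the path of its gate; this costs at most $4+(k-k_0)\leq k$. Finally take all the doors.\medskip

Conversely, consider a connected ordering of cost at most $k$ that starts at $u_0$. Let $b$ be either $y$ or a vertex $y_\iota$ that precedes $y$. By Lemma~\ref{door}, $b$ has no earlier neighbour in a door of which it is the head. If $b=y_\iota$, the door from $b$ to $y$ is untouched when $b$ is taken, as neither its tail nor its head came earlier. So $b$ is reached through its gate. The gate and its doors are attached to the rest of the graph only at $u_N$ and $b$. Hence $u_N$ and all inner vertices of the gate precede $b$.

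In particular, $u_N$ precedes all heads. The prefix that ends at $u_N$ must therefore contain all junctions and a complete route for each group. Choose the options of these routes.

Let $b$ be as above. Let $S$ be the prefix just before $b$, let $r$ be the number of open items, and let $C$ be the component of $G_0-S$ that contains $y$. Every $y_\iota\notin S$ lies in $C$, because its door to $y$ is untouched. If a door has its tail in $S$ and its head in $C$, then the tail or a vertex of the door lies in $N(C)$. We have one such door for each junction, two for each open item, one for each other chosen item, and one for each inner vertex of the gate to $b$. If this gate has size $\ell$, we obtain
$$k\ \geq\ |N(C)|\ \geq\ k_0+r+\ell .$$
For $b=y$ this gives $r=0$, so $y_\iota$ precedes $y$ for every chosen item $\iota$. For $b=y_\iota$ it gives $r\leq\rho(\iota)$.

Now fix $j$. Among the $3j$ chosen items of the first $j$ clauses, let $\iota$ be the one for which $y_\iota$ comes first. Just before $y_\iota$, all these items are open, so $\rho(\iota)\geq 3j$. Hence $\iota$ corresponds to a true position of clause $j$.
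\end{proof}

\subsection{Putting things together}

\begin{lemma}\label{ctwred}
Connected treewidth has a compact reduction.
\end{lemma}

\begin{proof}
Let $G$ consist of two copies of $G_0$ that share only $u_0$. If $\Phi$ has a solution, we start at $u_0$ and order the copies one after the other, so $\ctw(G)\leq k$. Conversely, in any connected ordering of $G$, the vertex $u_0$ comes first in at least one of the copies. The induced ordering of this copy is connected, and its cost is no larger. By Lemma~\ref{rooted}, $\Phi$ has a solution if and only if $\ctw(G)\leq k$.

There are $O(2^h\mu k)$ doors, each with $O(t^2\,2^{k/t})$ vertices, and $k=O(\mu+t)$. This gives the bound on the running time.

To bound the width, replace each door of $G_0$ by an edge from its tail to its head, and delete $y$ and $u_N$. The routes form a chain of parallel paths. Each $y_\iota$ is attached to an edge of a route, and its gate forms a fan with centre $y_\iota$. The gate to $y$ becomes a path. This graph has treewidth at most $2$. We add $y$ and $u_N$ to all its bags. Each door is then restored using bags that consist of two adjacent layers, the tail and the head. The resulting width is at most $\max\{4,2t+1\}$, and the same bound holds for $G$.
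\end{proof}

Theorem~\ref{main} follows by combining Lemma~\ref{compact} with Lemmata~\ref{pwred}, \ref{tdred} and~\ref{ctwred}.

\end{document}
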